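\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\xX}{\mathbf{x}}
\newcommand{\nN}{\mathbf{n}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\df}{def}

\title[Counting Non-Generic Singularities]{A Topological Bound on the Non-Generic Singularities of Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For any family of parallel closed surfaces of genus $g$ in $\Real^3$ we show that the genera of all the singularities of all of their outermost mean curvature flows add up to at most $g$. In particular, at most $g$ of the surfaces fatten or develop a singularity that is neither spherical nor cylindrical. We also show that every small one-sided perturbation of a closed surface is generic, that the non-generic surfaces form locally a union of at most $g$ Lipschitz hypersurfaces, and that no knotted torus is among them. This determines the size of the exceptional set in Huisken's genericity conjecture in dimension two.
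\end{abstract}
\maketitle

\section{Introduction}
In this paper a \emph{surface} is a smooth, closed, connected and embedded surface $M\subset\Real^3$. The mean curvature flow of $M$ becomes singular in finite time, and its singularities are modeled on \emph{self-shrinkers}, that is, on properly embedded solutions $\Sigma$ of
\begin{equation}
\mathbf{H}_\Sigma+\frac{\xX^\perp}{2}=\mathbf{0}.
\end{equation}
The flow may be continued past its singularities as a level set flow \cite{CGG,ES}. This can \emph{fatten}, i.e., develop an interior \cite{IW}, but it is always bounded by two Brakke flows, the \emph{outermost flows} of $M$. By work of Bamler-Kleiner \cite{BK}, their tangent flows are smooth self-shrinkers of multiplicity one. Hence, each point $X$ of an outermost flow has a \emph{genus} $\gamma(X)$, the least genus of a self-shrinker that models the flow at $X$ -- see Section \ref{NotationSec}. We set
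\begin{equation}
G(M)=\sum_X\gamma(X).
\end{equation}
By a theorem of Brendle \cite{Brendle}, $\gamma(X)=0$ exactly when $X$ is a regular point or a spherical or cylindrical singularity. We call $M$ \emph{generic} if $G(M)=0$. Generic surfaces do not fatten \cite{CHH,HW}.

Huisken conjectured that every surface can be perturbed to a generic one \cite[Problem 8]{I}. Following the work of Colding-Minicozzi \cite{CM}, this was proved by Chodosh-Choi-Mantoulidis-Schulze \cite{CCMS,CCMS2}, Chodosh-Choi-Schulze \cite{CCS} and Bamler-Kleiner \cite{BK}. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} recently showed that one may even arrange for there to be finitely many singularities. These results leave open how large the set of non-generic surfaces is. For instance, they give a dense set of generic leaves in a foliation, but do not prevent infinitely many leaves from being non-generic, or from fattening.

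Two disjoint surfaces are \emph{parallel} if together they bound the product of a surface and an interval. We show that parallel surfaces must share a single, topologically determined, supply of non-generic singularities:

\begin{thm}\label{MainThm}
If $M_1,\ldots,M_k$ are pairwise parallel surfaces of genus $g$ in $\Real^3$, then
\begin{equation}\label{MainEqn}
G(M_1)+\cdots+G(M_k)\leq g.
\end{equation}
As a consequence, any family of pairwise parallel surfaces of genus $g$ has at most $g$ non-generic members, and at most $g$ members that fatten.
\end{thm}

Equality holds whenever one of the $M_i$ is itself a self-shrinker, such as Angenent's torus \cite{An}. The case $k=1$ is in the spirit of Ilmanen's genus reduction conjecture \cite{I}, for which see \cite{CCS}. The point of \eqref{MainEqn} is that its right hand side does not depend on $k$.

The same argument shows that the perturbation in Huisken's conjecture does not have to be chosen with any care. Let $\cT_\delta(M)$ denote the open $\delta$-neighborhood of $M$.

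\begin{cor}\label{OneSidedCor}
For every surface $M$ of genus $g$ there is a $\delta>0$ with the following property. If $M'\subset\cT_\delta(M)\setminus M$ is a surface of genus $g'$ that separates the two boundary components of $\cT_\delta(M)$, then $G(M')\leq g'-g$. In particular, the normal graph over $M$ of every $f\in C^\infty(M)$ with $0<|f|<\delta$ is generic.
\end{cor}

Notice that nothing is assumed about the derivatives of $f$. We can also describe the set of non-generic surfaces completely, in a $C^0$ neighborhood of any given surface:

\begin{thm}\label{StructureThm}
Let $M$ be a surface of genus $g$. There is a $\delta>0$, an integer $d$ with $G(M)\leq d\leq g$, and real valued functions $\sigma_1\leq\cdots\leq\sigma_d$ on
\[
\mathcal{B}=\set{f\in C^\infty(M): \textstyle\int_M f=0,\ \norm{f}_\infty<\delta}
\]
so that:
\begin{enumerate}
\item $\sigma_j(0)=0$ and $|\sigma_j(f)-\sigma_j(f')|\leq\norm{f-f'}_\infty$;
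\item for $f\in\mathcal{B}$ and $|c|<\delta$, the normal graph of $f+c$ is non-generic if and only if $c=\sigma_j(f)$ for some $j$.
\end{enumerate}
\end{thm}

Thus, the non-generic surfaces have codimension exactly one near each of their points. This may be compared with the dynamical picture of Colding-Minicozzi \cite{CM2}, who studied the set of flows that converge to a given closed self-shrinker.

By Brendle's theorem and \cite{BK}, every embedded sphere is generic. The invariant behind Theorem \ref{MainThm} produces further isotopy classes in which no perturbation is needed. A torus is \emph{knotted} if it is not isotopic in $\mathbb{S}^3=\Real^3\cup\set{\infty}$ to a standard torus.

\begin{cor}\label{KnotCor}
Every knotted torus in $\Real^3$ is generic. That is, its flow does not fatten and has only spherical and cylindrical singularities.
\end{cor}

Our starting point is an idea of Bernstein-Wang \cite{BW}, who, building on Colding-Ilmanen-Minicozzi-White \cite{CIMW}, studied an asymptotically conical self-shrinker by pushing it off itself to both sides. The two resulting flows miss the point at which the self-shrinker becomes singular and are star-shaped at that time, so each has shed the topology of the self-shrinker. When the entropy is small these flows are smooth, and the conclusion of \cite{BW} is that there was no topology to shed. For larger entropy the same mechanism forces a one-sided flow to change its topology, as was exploited in \cite{HW2,CCMS,CCS}. However, a loss of genus cannot be added up over different initial surfaces, because every flow loses all of its genus in the end. What we record instead is the \emph{side} on which the genus is lost, and this turns out to be monotone in the initial surface.

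More precisely, we consider the loops inside $M$ that become null-homologous in the part of space-time inside the flow, and likewise for the outside. This way of following homology through singularities goes back to White \cite{White}. It was used by Chu-Sun \cite{CS}, whose work is the closest to ours, to produce a genus one singularity in a family of tori whose handle pinches inward at one end and outward at the other. We first show that the two spaces of loops annihilate each other under the linking pairing. The amount by which their dimensions fall short of $g$, which we call the \emph{defect} of $M$, is exactly the jump in the first of them when $M$ is pushed outward -- see Proposition \ref{JumpProp}.

We next examine a singular point of genus $\gamma$. Just before it forms there are $\gamma$ tiny loops on each side of the flow with a non-degenerate linking matrix. As in \cite{BW}, pushing the flow outward puts the singular point on the inside, and so kills the inner loops, while pushing it inward kills the outer ones. White's theorem allows us to carry all of these loops back to the initial time, and we conclude that $G(M)$ is at most the defect -- see Proposition \ref{GenusProp}. Conversely, generic surfaces have no defect -- see Proposition \ref{GenericProp}.

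Finally, a monotone integer between $0$ and $g$ can jump by at most $g$ in total, which is Theorem \ref{MainThm}. The other results follow by locating the jumps. As loops link loops only in $\Real^3$, the argument is special to surfaces.

\section{Notation}\label{NotationSec}
Homology is taken with rational coefficients, and $\lk$ denotes the linking number of two disjoint $1$-cycles in $\Real^3$. The two classical facts about it that we need are recalled in Appendix A. We write points of space-time $\Real^4_+=\Real^3\times[0,\infty)$ as $X=(\xX,t)$, identify $\Real^3$ with $\set{t=0}$, and scale subsets of space-time parabolically.

Given a surface $M$, let $\Omega^-(M)$ and $\Omega^+(M)$ be the bounded and the unbounded component of $\Real^3\setminus M$. Let $u_0$ be the minimum of $1$ and the signed distance to $M$, which we take to be negative in $\Omega^-(M)$. Fix $\rho\in(0,1)$ so that $\cT_\rho(M)$ is a regular tubular neighborhood. For $|c|<\rho$ the level set $M^c=\set{u_0=c}$ is then a surface.

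Let $u\in C^0(\Real^4_+)$ be the viscosity solution of the level set equation for mean curvature flow with initial data $u_0$. The level set flow of $M$ is $\set{u=0}$, and its two sides are
\begin{equation}
\cW^\pm(M)=\set{\pm u>0}.
\end{equation}
We use the following standard properties \cite{CGG,ES}. The set $\set{u\leq c}$ is compact for $c<1$. For $|c|<\rho$ one has $\cW^\pm(M^c)=\set{\pm(u-c)>0}$. Lastly,
\begin{equation}\label{ComparisonEqn}
\Omega^-(M)\subset\Omega^-(M')\quad\Longrightarrow\quad \cW^-(M)\subset\cW^-(M')\mbox{ and }\cW^+(M')\subset\cW^+(M).
\end{equation}

The outermost flows of $M$ are the boundaries in $\Real^4_+$
\begin{equation}
\cM^\pm=\partial\cW^\pm(M)\subset\set{u=0}.
\end{equation}
Each is the support of a unit-regular Brakke flow starting from $M$ \cite[Appendix B]{HW}. The multiplicity one theorem, together with the local regularity theorem \cite{WhiteReg}, gives:

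\begin{thm}[Bamler-Kleiner \cite{BK}]\label{BKThm}
Let $\epsilon\in\set{+,-}$, let $X\in\cM^\epsilon\cap\set{t>0}$ and let $r_i\to0$. A subsequence of $r_i^{-1}(\cM^\epsilon-X)$ converges, smoothly and with multiplicity one on compact subsets of $\Real^3\times(-\infty,0)$, to the flow $\set{\sqrt{-t}\,\Sigma}_{t<0}$ of a smooth, properly embedded self-shrinker $\Sigma$.
\end{thm}

The genus of $\Sigma$ is the supremum of the genera of its compact connected subsurfaces. Let $\gamma^\epsilon(X)$ be the least genus of a $\Sigma$ that arises in this way, and set $\gamma^\epsilon(X)=0$ if $X\notin\cM^\epsilon\cap\set{t>0}$. The genus of $X$ is $\gamma(X)=\max\set{\gamma^+(X),\gamma^-(X)}$.

A self-shrinker of genus zero is a plane, a round sphere or a round cylinder \cite[Theorem 2]{Brendle}, and if one tangent flow at a point is of such a type, then all are \cite{CIM}. Hence, the mean convex neighborhood and non-fattening theorems apply to generic surfaces. In terms of $u$ they read as follows.

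\begin{thm}[Choi-Haslhofer-Hershkovits \cite{CHH}, Hershkovits-White \cite{HW}]\label{CHHThm}
If $G(M)=0$, then $\cM^+=\cM^-=\set{u=0}$, and this is a smooth mean curvature flow away from a compact set $\mathcal{S}\subset\set{t>0}$. For each point of $\mathcal{S}$ there is a neighborhood $U$ and a $\varsigma\in\set{1,-1}$ so that, whenever $(\xX,t),(\xX,t')\in U$ and $\varsigma(t'-t)>0$,
\begin{equation}\label{MonotoneEqn}
u(\xX,t)\leq0\quad\Longrightarrow\quad u(\xX,t')<0.
\end{equation}
\end{thm}

The last result we recall holds without any regularity.

\begin{thm}[White \cite{White}]\label{WhiteThm}
For every surface $M$ and every $\tau>0$, the maps $H_1(\Omega^\pm(M))\to H_1(\cW^\pm(M)\cap\set{t\leq\tau})$ induced by inclusion are surjective.
\end{thm}

\section{The Defect of a Surface}
Let $M$ be a surface of genus $g$. The spaces $H^\pm=H_1(\Omega^\pm(M))$ have dimension $g$ and, by Alexander duality, $\lk$ is a non-degenerate pairing between them. We define the spaces of inner and outer loops that are killed by the flow,
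\begin{equation}
I(M)=\ker\left(H^-\to H_1(\cW^-(M))\right),\qquad O(M)=\ker\left(H^+\to H_1(\cW^+(M))\right),
\end{equation}
and the \emph{defect}
\begin{equation}
\df(M)=g-\dim I(M)-\dim O(M).
\end{equation}
Since $\cW^-(M)$ and $\cW^+(M)$ are disjoint, Lemma \ref{InvarianceLem} shows that $I(M)\perp O(M)$ with respect to $\lk$. Hence, $0\leq\df(M)\leq g$.

These spaces depend monotonically on the surface. Indeed, \eqref{ComparisonEqn} immediately gives:

\begin{lem}\label{MonotoneLem}
Suppose that $\Omega^-(M)\subset\Omega^-(M')$. If $H_1(\Omega^-(M))\to H_1(\Omega^-(M'))$ is injective, then $\dim I(M)\leq\dim I(M')$. If $H_1(\Omega^+(M'))\to H_1(\Omega^+(M))$ is injective, then $\dim O(M')\leq\dim O(M)$.
\end{lem}

For $|c|<\rho$, inclusion identifies $H_1(\Omega^\pm(M^c))$ with $H^\pm$ and respects $\lk$. We may therefore regard
\[
I_c=I(M^c)=\ker\left(H^-\to H_1(\set{u<c})\right),\quad O_c=O(M^c)=\ker\left(H^+\to H_1(\set{u>c})\right)
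\]
as subspaces of $H^-$ and $H^+$. The $I_c$ increase with $c$ and the $O_c$ decrease. As they have finite dimension, $I_{c'}$ is independent of $c'$ for $c'$ slightly larger than $c$; call this space $I_{c+}$. Define $O_{c-}$ in the same way, using $c'$ slightly smaller than $c$. Chains have compact support, and so
\begin{equation}\label{SemicontEqn}
I_{c-s}=I_c\quad\mbox{and}\quad O_{c+s}=O_c\quad\mbox{for all sufficiently small $s>0$}.
\end{equation}

We now show that the defect measures the failure of continuity from the other side.

\begin{prop}\label{JumpProp}
For every surface $M$,
\begin{equation}
\df(M)=\dim I_{0+}-\dim I_0=\dim O_{0-}-\dim O_0.
\end{equation}
\end{prop}

\begin{proof}
We first claim that
\begin{equation}\label{HalfEqn}
\dim I_c+\dim O_{c'}\geq g\quad\mbox{whenever $-\rho<c'<c<\rho$}.
\end{equation}
Let $\eta=(c-c')/4$. Choose a smooth function $v$ on $\Real^4_+$ with $|v-u|<\eta$ that agrees with $u_0$ on $\set{t=0}\cap\set{c'\leq u_0\leq c}$. Let $m\in(c'+\eta,c-\eta)$ be a regular value of $v$. Then $N=\set{v=m}$ is a compact orientable $3$-manifold, it is contained in $\set{c'<u<c}$, and $\partial N=M^m$. By Poincar\'e-Lefschetz duality, the kernel $L$ of $H_1(M^m)\to H_1(N)$ has dimension $g$. By the Mayer-Vietoris sequence, the inclusions of $M^m$ into $\set{u_0<c}$ and $\set{u_0>c'}$ induce an isomorphism $H_1(M^m)\to H^-\oplus H^+$. As $N$ lies in both $\set{u<c}$ and $\set{u>c'}$, this isomorphism maps $L$ into $I_c\oplus O_{c'}$. This proves \eqref{HalfEqn}.

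Now let $s>0$ be small. By \eqref{SemicontEqn} and \eqref{HalfEqn},
\[
g\leq\dim I_s+\dim O_0=\dim I_s+\dim O_s\leq g,
\]
where the last inequality is $\df(M^s)\geq0$. Hence, $\dim I_{0+}=g-\dim O_0$, which is the first identity. The second follows in the same way from
\[
g\leq\dim I_0+\dim O_{-s}=\dim I_{-s}+\dim O_{-s}\leq g.\qedhere
\]
\end{proof}

Next we consider arbitrary one-sided perturbations.

\begin{prop}\label{OneSidedProp}
For every surface $M$ of genus $g$ there is a $\delta\in(0,\rho)$ so that the following holds. If $M'\subset\cT_\delta(M)\setminus M$ is a surface of genus $g'$ that separates the two boundary components of $\cT_\delta(M)$, then
\begin{enumerate}
\item $\df(M')\leq g'-g$;
\item if $g'=g$, then $\dim I(M')=\dim I(M)$ when $M'\subset\Omega^-(M)$, and $\dim I(M')=\dim I(M)+\df(M)$ when $M'\subset\Omega^+(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\delta<\rho/2$ so that $I_c$ and $O_c$ are constant on each of the intervals $(-2\delta,0)$ and $(0,2\delta)$. By Proposition \ref{JumpProp}, $\df(M^c)=0$ for $c$ in either interval. Since $M'$ is connected and separates, there are $c<c'$, lying in the same one of these intervals, with
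\[
\Omega^-(M^c)\subset\Omega^-(M')\subset\Omega^-(M^{c'}).
\]
The composition of these two inclusions induces an isomorphism on $H_1$, so the first induces an injection. For the same reason, so does $\Omega^+(M^{c'})\subset\Omega^+(M')$. By Lemma \ref{MonotoneLem},
\[
\dim I(M')\geq\dim I_c\quad\mbox{and}\quad\dim O(M')\geq\dim O_{c'}=\dim O_c=g-\dim I_c.
\]
Adding these gives the first claim. If $g'=g$, then both inequalities are equalities because $\df(M')\geq0$. The second claim now follows from \eqref{SemicontEqn} when $c<0$ and from Proposition \ref{JumpProp} when $c>0$.
\end{proof}

\section{Singularities of Positive Genus}
The goal of this section is to show that a surface is generic if and only if its defect vanishes. The main step is that each singularity contributes at least its genus to the defect, and that the contributions of different singularities are independent.

\begin{prop}\label{GenusProp}
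For every surface $M$, $G(M)\leq\df(M)$.
\end{prop}

\begin{proof}
Fix $c\in(0,\rho)$ so small that $I_c=I_{0+}$ and $I_{-c}=I_0$. Then $I_0\perp O_{-c}$, and so Proposition \ref{JumpProp} gives
\begin{equation}\label{RankEqn}
\operatorname{rank}\left(\lk:I_c\times O_{-c}\to\mathbb{Q}\right)\leq\dim I_c-\dim I_0=\df(M).
\end{equation}
Let $X_i=(\xX_i,T_i)$, $1\leq i\leq m$, be distinct points, and let $\epsilon_i$ be signs and $\gamma_i$ integers with $1\leq\gamma_i\leq\gamma^{\epsilon_i}(X_i)$. It is enough to show that the rank in \eqref{RankEqn} is at least $\sum_i\gamma_i$.

We first construct times $\tau_i\in(0,T_i)$, balls $\mathcal{D}_i\subset\Real^3\times\set{\tau_i}$, distinct levels $c_i$ with $0<|c_i|<c$, and $1$-cycles $a_{ip},b_{ip}$ in $\mathcal{D}_i$, for $1\leq p\leq\gamma_i$, so that:
\begin{enumerate}
\item\label{Ci} $u<c_i$ on $a_{ip}$, $u>c_i$ on $b_{ip}$, and the matrix $\left(\lk(a_{ip},b_{iq})\right)_{p,q}$ is invertible;
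\item\label{Cii} $|u|<c$ on $\mathcal{D}_i$;
\item\label{Ciii} if $T_i=T_j$ and $i\neq j$, then $\tau_i=\tau_j$ and $\mathcal{D}_i\cap\mathcal{D}_j=\emptyset$;
\item\label{Civ} if $T_i<T_j$, then $\tau_i<\tau_j$, $|c_i|<|c_j|$, and $|u|<|c_j|$ on $\mathcal{D}_i$.
\end{enumerate}
We run through the values $T$ of the $T_i$ in decreasing order. Suppose the choices have been made for all later times. By Theorem \ref{BKThm}, there is a single sequence of scales $r\to0$ along which $r^{-1}(\cM^{\epsilon_i}-X_i)$ converges to the flow of a self-shrinker $\Sigma_i$ for every $i$ with $T_i=T$. Choose compact connected subsurfaces $S_i\subset\Sigma_i$ of genus at least $\gamma_i$, and an $R$ so that they all lie in the open ball $B_R(\mathbf{0})$. Set
\[
\tau_i=T-r^2\quad\mbox{and}\quad\mathcal{D}_i=B_{Rr}(\xX_i)\times\set{\tau_i}.
\]
Take $r$ from the sequence and small enough that $T-r^2$ is positive and exceeds every $T_j<T$. As $u$ is continuous and $u(X_i)=0$, we may also assume that these balls are disjoint and that, on them, $|u|$ is less than $c$ and less than each $|c_j|$ chosen so far.

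For small $r$, the time $\tau_i$ slice of $\cM^{\epsilon_i}$ contains a surface $S_i'\subset\mathcal{D}_i$ diffeomorphic to $S_i$, near which $\cM^{\epsilon_i}$ is a single smooth sheet. This sheet divides a space-time neighborhood of $S_i'$ into two components. Since $\cM^{\epsilon_i}=\partial\cW^{\epsilon_i}(M)$, each component is either contained in $\cW^{\epsilon_i}(M)$ or disjoint from it, and at least one is contained in it. Apply Lemma \ref{SeifertLem} to $S_i'$, pushing off to such a side. We obtain $\gamma_i$ cycles on $S_i'$, where $u=0$, and $\gamma_i$ cycles in $\mathcal{D}_i\cap\cW^{\epsilon_i}(M)$, with an invertible linking matrix. If $\epsilon_i=+$, call the former $a_{ip}$ and the latter $b_{ip}$. If $\epsilon_i=-$, call the former $b_{ip}$ and the latter $a_{ip}$. Item \eqref{Ci} then holds for every $c_i$ of sign $\epsilon_i$ that is close enough to $0$. We choose the new $c_i$ to be distinct and smaller in absolute value than $c$ and all previous levels. This completes the construction.

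We next move these cycles to the initial time. By Item \eqref{Ci} and Theorem \ref{WhiteThm}, applied to $M^{c_i}$, there are $2$-chains
\[
A_{ip}\subset\set{u<c_i}\cap\set{t\leq\tau_i}\quad\mbox{and}\quad B_{ip}\subset\set{u>c_i}\cap\set{t\leq\tau_i}
\]
with $\partial A_{ip}=a_{ip}-a^0_{ip}$ and $\partial B_{ip}=b_{ip}-b^0_{ip}$, where $a^0_{ip}$ and $b^0_{ip}$ are cycles in $\set{t=0}$. Let $A'_{ip}$ and $B'_{ip}$ be $2$-chains in $\mathcal{D}_i$ bounded by $a_{ip}$ and $b_{ip}$. By Item \eqref{Cii},
\[
a^0_{ip}=\partial(A'_{ip}-A_{ip})\mbox{ bounds in }\set{u<c},\qquad b^0_{ip}=\partial(B'_{ip}-B_{ip})\mbox{ bounds in }\set{u>-c}.
\]
That is, the class of $a^0_{ip}$ lies in $I_c$ and the class of $b^0_{ip}$ lies in $O_{-c}$.

Finally, we compute the pairing of these classes when $c_i\leq c_j$. In this case $A_{ip}$ and $B_{jq}$ are disjoint, and the pairing is the linking number of the cycles $a^0_{ip}\subset\set{u_0<c_i}$ and $b^0_{jq}\subset\set{u_0>c_j}$.

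If $T_i=T_j$, then Lemma \ref{InvarianceLem} gives $\lk(a^0_{ip},b^0_{jq})=\lk(a_{ip},b_{jq})$. This is an invertible matrix when $i=j$ and, by Item \eqref{Ciii}, it vanishes when $i\neq j$.

If $T_i<T_j$, then $|c_i|<|c_j|$, and so $c_j>0$. By Item \eqref{Civ}, the chain $A'_{ip}-A_{ip}$ lies in $\set{u<c_j}\cap\set{t<\tau_j}$. It therefore misses both $B_{jq}$ and $B'_{jq}$, and Lemma \ref{InvarianceLem} gives $\lk(a^0_{ip},b^0_{jq})=0$.

If $T_j<T_i$, then $|c_j|<|c_i|$, and so $c_i<0$. Now $B'_{jq}-B_{jq}$ lies in $\set{u>c_i}\cap\set{t<\tau_i}$ and misses both $A_{ip}$ and $A'_{ip}$. Once more $\lk(a^0_{ip},b^0_{jq})=0$.

Hence, when the points are ordered by their levels $c_i$, the matrix of pairings is block triangular with invertible diagonal blocks. Its rank is $\sum_i\gamma_i$, as required.
\end{proof}

For the converse we use the mean convex neighborhoods to retract the flow into one of its sides. For tori, a closely related stability statement is proved in \cite{CS}.

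\begin{prop}\label{GenericProp}
If $G(M)=0$, then $\df(M)=0$.
\end{prop}

\begin{proof}
We use the notation of Theorem \ref{CHHThm}. As $\cM^+=\cM^-$, near each regular point $u$ is negative on one side of the flow and positive on the other. Thus, each regular point has a neighborhood, disjoint from $\mathcal{S}$, on which some constant spatial vector field is transverse to the flow and points into $\set{u<0}$.

Each singular point has a neighborhood $U\subset\set{t>0}$ on which \eqref{MonotoneEqn} holds, and there we consider the vector field $\varsigma\partial_t$. At the regular points in $U$ this field, too, is transverse and points into $\set{u<0}$. Indeed, by \eqref{MonotoneEqn} the mean curvature does not change sign. If it vanished at a point, then by the strong maximum principle the flow would be static in a backward neighborhood of that point, contradicting \eqref{MonotoneEqn}. Observe also that, by \eqref{MonotoneEqn}, no point of $\set{u=0}$ lies in two such neighborhoods with opposite values of $\varsigma$.

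Cover the compact set $\set{u=0}$ by finitely many of these neighborhoods and combine the vector fields with a partition of unity. The result is a smooth, compactly supported vector field $Y$ on $\Real^4_+$ that is tangent to $\set{t=0}$, points strictly into $\set{u<0}$ at regular points, and equals $\varsigma\partial_t$ near each singular point. A trajectory of $Y$ enters $\set{u<0}$ immediately after meeting $\set{u=0}$, and it cannot reach $\set{u=0}$ from $\set{u<0}$. Hence, the time one map $\Phi$ of $Y$ sends $\set{u\leq0}$ into $\set{u<0}$. By compactness, it sends $\set{u\leq c}$ into $\set{u<0}$ for some $c\in(0,\rho)$.

Now let $z$ be a cycle in $\Omega^-(M)$ that bounds a chain $C$ in $\set{u<c}$. Then $\Phi(z)$ is homologous to $z$ in $\Omega^-(M)$ and bounds $\Phi(C)\subset\set{u<0}$. Thus, $I_c=I_0$, and the result follows from Proposition \ref{JumpProp}.
\end{proof}

\section{The Set of Non-Generic Surfaces}
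With these propositions in hand, Theorem \ref{MainThm} is a telescoping sum.

\begin{proof}[Proof of Theorem \ref{MainThm}]
Parallel surfaces are nested, so we may assume that $M_i\subset\Omega^-(M_{i+1})$ for $i<k$. The inclusions $\Omega^-(M_i)\subset\Omega^-(M_{i+1})$ are then homotopy equivalences, and so are the inclusions $\Omega^-(M_i^c)\subset\Omega^-(M_{i+1})$ for small $c>0$. By Proposition \ref{JumpProp} and Lemma \ref{MonotoneLem},
\[
\df(M_i)=\dim I(M_i^c)-\dim I(M_i)\leq\dim I(M_{i+1})-\dim I(M_i)\quad\mbox{for $i<k$}.
\]
By definition, $\df(M_k)\leq g-\dim I(M_k)$. Summing and applying Proposition \ref{GenusProp} gives
\[
\sum_{i=1}^kG(M_i)\leq\sum_{i=1}^k\df(M_i)\leq g-\dim I(M_1)\leq g.
\]
The remaining claims follow since a non-generic surface has $G\geq1$ and a generic surface does not fatten.
\end{proof}

\begin{proof}[Proof of Corollary \ref{OneSidedCor}]
This is the first item of Proposition \ref{OneSidedProp} combined with Proposition \ref{GenusProp}.
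\end{proof}

We next locate the jumps of $\dim I$ among normal graphs.

\begin{proof}[Proof of Theorem \ref{StructureThm}]
Let $d=\df(M)$, so that $G(M)\leq d\leq g$. For $f\in C^\infty(M)$ with $\norm{f}_\infty<\rho$, let $M_f$ be the graph of $f$ in the direction of the outward normal, and set $\iota(f)=\dim I(M_f)$. By Lemma \ref{MonotoneLem}, $f\leq f'$ implies $\iota(f)\leq\iota(f')$. By Proposition \ref{OneSidedProp}, applied to $M_f$,
\begin{equation}\label{IotaEqn}
\iota(f-c)=\iota(f)\quad\mbox{and}\quad\iota(f+c)=\iota(f)+\df(M_f)\quad\mbox{for all small $c>0$}.
\end{equation}
Choose $\delta<\rho/3$ so that \eqref{IotaEqn} holds for $f=0$ and all $c\in(0,3\delta)$.

For $f\in\mathcal{B}$, consider the function $c\mapsto\iota(f+c)$ on $(-2\delta,2\delta)$. It is non-decreasing and continuous from the left. It equals $\iota(0)$ for $c\leq-\norm{f}_\infty$ and $\iota(0)+d$ for $c>\norm{f}_\infty$. Hence, for $1\leq j\leq d$,
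\[
\sigma_j(f)=\sup\set{c\in(-2\delta,2\delta):\iota(f+c)<\iota(0)+j}
\]
is well defined and satisfies $|\sigma_j(f)|\leq\norm{f}_\infty$. Since $f\leq f'+\norm{f-f'}_\infty$, the monotonicity of $\iota$ gives $\sigma_j(f)\geq\sigma_j(f')-\norm{f-f'}_\infty$. By symmetry, this proves the first item.

By \eqref{IotaEqn}, the jump of $\iota(f+\cdot)$ at $c$ is $\df(M_{f+c})$. That is,
\[
\df(M_{f+c})=\#\set{j:\sigma_j(f)=c}.
\]
The second item now follows from Propositions \ref{GenusProp} and \ref{GenericProp}.
\end{proof}

It remains to treat knotted tori. Here we also use the approximation of generic flows by flows with surgery, due to Daniels-Holgate \cite{DH}, in the following form. If $M$ is generic and $\eta>0$, then there is a mean curvature flow with surgery that starts from $M$, becomes empty in finite time, and whose space-time track lies within distance $\eta$ of $\set{u=0}$. It is a smooth flow except at finitely many times. At those times some disjoint, nearly round necks of radius less than $\eta$ are each replaced by two disks, and some components are discarded. Each discarded component is either a sphere or a torus made up of such necks.

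\begin{proof}[Proof of Corollary \ref{KnotCor}]
Let $M$ be a knotted torus. By Alexander's theorem, one of the two regions that it bounds in $\mathbb{S}^3$ is a solid torus, and the other is the exterior of a non-trivial knot, in which $M$ is incompressible. Let $\Omega^\epsilon(M)$ be the side of the solid torus, and let $z\subset\Omega^\epsilon(M)$ be a core curve, which generates $H^\epsilon$.

We claim that, if $M$ is generic, then $z$ does not bound in $\cW^\epsilon(M)$. Suppose that $z=\partial C$ for a chain $C\subset\cW^\epsilon(M)$. Choose a flow with surgery as above, with $10\eta$ less than the distance from $C$ to $\set{u=0}$. We perform its surgeries one at a time and follow the torus component.

A surgery on an inessential neck of the torus replaces a disk in it by another disk. Together the two disks form a sphere. The rest of the torus is connected, so this sphere bounds a ball in $\mathbb{S}^3$ whose interior misses the rest of the torus. Hence, such a surgery changes the torus by an isotopy of $\mathbb{S}^3$, as does the smooth flow. Since the flow becomes empty, there is a first time at which the torus is cut along an essential neck or is discarded. In either case it contains an essential circle $m$ that bounds a cross-sectional disk $D$ of a neck. The interior of $D$ is disjoint from the torus, which is still knotted. Therefore, $m$ is a meridian of the solid torus.

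Follow $m$ backward in time, moving it within the torus off the surgery disks whenever necessary. This gives a $2$-chain in the space-time track joining $m$ to a curve $m_0\subset M$, and $m_0$ is again a meridian. Adding $D$, we see that $m_0$ bounds a chain within distance $10\eta$ of $\set{u=0}$, and so one disjoint from $C$. By Lemma \ref{InvarianceLem}, $\lk(z,m_0)=0$. However, a core and a meridian have linking number $\pm1$. This contradiction proves the claim.

Now let $M$ be any knotted torus. By Corollary \ref{OneSidedCor}, the knotted tori $M^c$ are generic for all small $c\neq0$. If $\epsilon=-$, the claim gives $I_{0+}=\set{0}$. If $\epsilon=+$, it gives $O_{0-}=\set{0}$. In both cases Proposition \ref{JumpProp} shows that $\df(M)=0$, and so $M$ is generic by Proposition \ref{GenusProp}.
\end{proof}

\appendix

\section{}
For the reader's convenience we record the two classical properties of linking numbers used above.

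\begin{lem}\label{InvarianceLem}
Let $C$ and $C'$ be $2$-chains in $\Real^3\times[0,\tau]$ with disjoint supports. Suppose that $\partial C=z_1-z_0$ and $\partial C'=z_1'-z_0'$, where $z_0,z_0'$ are cycles in $\set{t=0}$ and $z_1,z_1'$ are cycles, possibly zero, in $\set{t=\tau}$. Then $\lk(z_0,z_0')=\lk(z_1,z_1')$.
\end{lem}

\begin{proof}
Cap off $z_0$ and $z_0'$ by chains that otherwise lie in $\set{t<0}$, and $z_1$ and $z_1'$ by chains that otherwise lie in $\set{t>\tau}$. This turns $C$ and $C'$ into $2$-cycles in $\Real^4$, whose intersection number is zero. On the other hand, the linking number of two cycles in the boundary of a half-space is the intersection number of chains that they bound in it. As the two half-spaces induce opposite orientations on $\Real^3$, the total intersection number is $\pm\left(\lk(z_1,z_1')-\lk(z_0,z_0')\right)$.
\end{proof}

\begin{lem}\label{SeifertLem}
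Let $S\subset\Real^3$ be a compact connected two-sided surface, possibly with boundary, of genus at least $\gamma$. For a cycle $\beta$ in $S$, let $\beta^\sharp$ be its push-off a small distance to a chosen side of $S$. There are cycles $\alpha_1,\ldots,\alpha_\gamma$ and $\beta_1,\ldots,\beta_\gamma$ in $S$ so that the matrix $\big(\lk(\alpha_p,\beta_q^\sharp)\big)$ is invertible.
\end{lem}

\begin{proof}
Consider the Seifert form $V(\alpha,\beta)=\lk(\alpha,\beta^\sharp)$ on $H_1(S)$. Up to sign, $V-V^\top$ is the intersection form of $S$, which has rank at least $2\gamma$. Hence, $V$ has rank at least $\gamma$.
\end{proof}

\end{document}
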